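\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Gtwo}{\mathrm{G}_2}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title[Nearly parallel $\Gtwo$-manifolds with four-torus symmetry]
{Compact nearly parallel $\Gtwo$-manifolds\\ with four-torus symmetry}
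\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that nearly parallel $\Gtwo$-structures invariant under a
four-dimensional torus correspond locally to convex hypersurfaces of $\R^4$
which have positive affine mean curvature and satisfy one equation of order six.
We deduce that a compact manifold with such a structure has $b_3=3b_2+5$ and
that, if it is simply connected, its cone has holonomy $\Spin(7)$. We then prove
that compact examples exist, which was an open problem. In fact, for every
sufficiently large $n$ there are infinitely many simply connected examples with
$b_2=n$.
\end{abstract}

\maketitle

\section{Introduction}

A $\Gtwo$-structure on a $7$-manifold $M$ is given by a positive $3$-form
$\varphi$. This form determines a metric $g_\varphi$, an orientation, and hence a
dual $4$-form $\psi=\star_\varphi\varphi$. The structure is \emph{coclosed} if
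$d\psi=0$, and \emph{nearly parallel} if $d\varphi$ is a non-zero constant
multiple of $\psi$. The first condition can be met on every closed spin
$7$-manifold \cite{CN}. The second one is much stronger: it forces $g_\varphi$ to
be Einstein with positive scalar curvature and, after rescaling, to be the link
of a cone with holonomy contained in $\Spin(7)$ \cite{Bar,FKMS}. A compact simply
connected nearly parallel $\Gtwo$-manifold is called \emph{proper} when this
holonomy is all of $\Spin(7)$. Otherwise it is Sasaki--Einstein.

Proper examples come from few sources. The homogeneous ones are the squashed
sphere, the Aloff--Wallach spaces and the Berger space \cite{FKMS}. Every
$3$-Sasakian $7$-manifold has a second Einstein metric, which is proper
\cite{FKMS,GS}, and in this way the second Betti number can be arbitrarily large
\cite{BGMR}. An inhomogeneous nearly parallel metric on the Berger space is the
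subject of the recent preprint \cite{SS}. All these manifolds have $b_3=0$.

Torus symmetry is a natural tool for finding more. Madsen and Swann \cite{MS}
described $\Spin(7)$-manifolds with a multi-Hamiltonian action of $T^4$ by a
system of equations for a symmetric $4\times4$ matrix. Russo and Swann \cite{RS}
studied nearly parallel $\Gtwo$-structures with $T^3$-symmetry, and pointed out
that no complete example with $T^4$-symmetry was known. Here the torus must
preserve $\varphi$, and not only the metric, so toric Sasaki--Einstein manifolds
do not qualify.

In this paper we settle this existence problem. We prove that \emph{for every
sufficiently large $n$ there are infinitely many pairwise non-homothetic compact
simply connected nearly parallel $\Gtwo$-manifolds with an effective
$T^4$-symmetry, $b_2=n$ and $b_3=3n+5$, and that all of them are proper}
(section \ref{sec:compact}, Theorem \ref{thm:main}). To our knowledge, they are
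also the first proper examples with $b_3\neq0$.

Our first step resembles the argument used by Bagaglini, Fern\'andez and Fino
\cite[Section 3]{BFF} for coclosed $\Gtwo$-structures on Lie algebras: the
contraction of $\psi$ with a central vector descends to the quotient, where it is
again closed and non-degenerate. We contract with the commuting generators of a
four-torus instead. This gives closed $\R^4$-valued $1$-forms on the orbit space,
whose primitives are a convex hypersurface of $\R^4$ and its affine conormal. The
nearly parallel condition becomes a single equation $\cM(h)=0$ for the support
function $h$ (section \ref{sec:reduction}, Proposition \ref{prop:local}). As in
\cite{BFF}, the reduction gives obstructions. In the compact case the orbit space
is $S^3$, the special orbits are labelled by primitive lattice vectors with sum
zero, and $b_3=3b_2+5$ (Theorem \ref{thm:orbits} and Corollary \ref{cor:betti}).

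In the construction, the special orbits appear as point masses on the right hand
side of the equation. The round sphere solves the equation with a uniform density
in place of these masses. In section \ref{sec:sources} we perturb it to a
solution with many well distributed point masses, and in section
\ref{sec:compact} we show that the resulting $\Gtwo$-structure extends smoothly
to a compact manifold (Theorem \ref{thm:existence}).

Several ingredients have precedents. The model at a special orbit is that of
Gibbons and Hawking \cite{GH}. Donaldson \cite{Don} extended their ansatz to a
class of torsion-free $\Gtwo$-structures, governed by a real Monge--Amp\`ere
equation and a linear equation. A Monge--Amp\`ere reduction for toric nearly
K\"ahler $6$-manifolds is due to Moroianu and Nagy \cite{MN}, and our description
of the orbit space follows the use of multi-moment maps in \cite{Dixon,MS}.
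Comparing localised sources with a smeared distribution is a familiar idea in
supergravity.

\section{Preliminaries on stable forms and convex hypersurfaces}

In this section we fix the notation and prove the identities used later.
Throughout, $(i,j,k)$ is a cyclic permutation of $(1,2,3)$, and an unlabelled sum
runs over the three such permutations. We abbreviate $e^j\wedge e^k$ to $e^{jk}$.

\subsection{Stable forms in dimension seven}

For a positive $3$-form $\varphi$ on a $7$-dimensional vector space there is an
orthonormal coframe $\eta^0,\dots,\eta^3,\epsilon^1,\epsilon^2,\epsilon^3$, which
we call \emph{adapted}, such that
\begin{equation}\label{eq:model}
\begin{aligned}
\varphi&=\eta^{123}+\sum\eta^0\wedge\epsilon^i\wedge\eta^i
          -\sum\epsilon^{jk}\wedge\eta^i,\\
\psi&=\sum\eta^0\wedge\epsilon^i\wedge\eta^{jk}
          -\sum\epsilon^{jk}\wedge\eta^{jk}-\eta^0\wedge\epsilon^{123}.
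\end{aligned}
\end{equation}
Changing the signs of $\eta^0$ and of all the $\epsilon^i$ gives another adapted
coframe.

\begin{lemma}\label{lem:plane}
If $\psi$ vanishes on a $4$-plane $E$, then $E=\bigcap_i\ker\epsilon^i$ for some
adapted coframe.
\end{lemma}

\begin{proof}
Since $\dim E=4$, there is a unit vector $X\in E$ with $(\iota_X\varphi)|_E=0$.
The forms $\iota_X\varphi$ and $-\iota_X\psi$ define an $\SU(3)$-structure on
$X^\perp$ (see \cite[Section 3]{BFF}), and both vanish on $E\cap X^\perp$. So
this $3$-plane is special Lagrangian. Now $\Gtwo$ is transitive on unit vectors
and $\SU(3)$ is transitive on special Lagrangian planes. Hence all planes $E$ as
in the statement are $\Gtwo$-equivalent, and $\bigcap_i\ker\epsilon^i$ is one of
them.
\end{proof}

Multiplying $\varphi$ by a non-zero constant, we always normalise a nearly
parallel structure so that
$$
d\varphi=\psi .
$$
Then $\mathrm{Ric}=\frac38g_\varphi$, and the cone metric
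$dr^2+\frac1{16}r^2g_\varphi$ has a parallel $\Spin(7)$-form determined by
$\varphi$. If $M$ is compact and simply connected, either the cone has holonomy
$\Spin(7)$ or $\SU(4)$, or $M$ is $3$-Sasakian \cite{Bar,FKMS}. In the last case
$b_3(M)=0$ \cite{GS}.

\subsection{Convex hypersurfaces in dimension four}\label{sec:convex}

Let $u$ be the position vector of the unit sphere $S^3\subset\R^4$, and let
$\nabla$ and $\vol_0$ be its Levi-Civita connection and its volume form. For a
function $z$ on an open subset of $S^3$ put $A_z=\nabla^2z+zI$. The extension of
$z$ which is homogeneous of degree one has gradient $zu+\nabla z$, and its
Hessian on $u^\perp$ is $A_z$.

Let $h$ be a smooth function with $A_h>0$. As $A_h$ is a Codazzi tensor, its
cofactor tensor $U=\cof A_h$ is divergence free, and we set
$$
L_hz=\tr(UA_z)=\dv(U\nabla z)+z\tr U .
$$
We also define
\begin{gather*}
b=(\det A_h)^{-1/5},\qquad p=hu+\nabla h,\qquad \xi=bu+\nabla b,\qquad \mu=u/b,\\
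\gamma=b^{-1}A_h,\qquad S=A_h^{-1}A_b,\qquad
W=\tfrac25\tr S,\qquad w=bW=\tfrac25\,b^6L_hb .
\end{gather*}
The map $p$ parametrises the hypersurface with support function $h$. Up to sign
conventions, $\xi$, $\mu$, $\gamma$ and $S$ are its affine normal, conormal,
Blaschke metric and affine shape operator \cite{NS}, and $W$ is $6/5$ times its
affine mean curvature. Since $dp=A_h$ and $d\xi=A_b=dp\circ S$, we have
\begin{gather*}
\langle\mu,\xi\rangle=1,\qquad \langle\mu,dp\rangle=\langle d\mu,\xi\rangle=0,
\qquad \langle d\mu,dp\rangle=\gamma,\\
\vol_\gamma=b^{-4}\vol_0=\tfrac16\det(\mu,d\mu,d\mu,d\mu).
\end{gather*}
Given an oriented $\gamma$-orthonormal coframe $e^1,e^2,e^3$, write
$$
d\mu=\sum e^ia_i,\qquad dp=\sum e^i\alpha_i .
$$
Then $(\mu,a_1,a_2,a_3)$ and $(\xi,\alpha_1,\alpha_2,\alpha_3)$ are dual bases of
$\R^4$ with determinant one. At any given point we can assume that
$d\xi=\sum s_ie^i\alpha_i$, where the $s_i$ are the eigenvalues of $S$.

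Let $*$ and $\Delta_\gamma=*d{*}d$ be the Hodge operator and the Laplacian of
$\gamma$. Define the triple product by
$\langle[x,y,z],t\rangle=\det(t,x,y,z)$. As with $\det$, we extend it to vector
valued forms using the wedge product. Put
\begin{align}
\cM(h)&=2\tr\big((\cof A_b)A_h\big)-L_hw,\label{eq:M}\\
F(h)&=\mu\,{*dW}-W{*d\mu}-[\xi,d\xi,dp].\label{eq:F}
\end{align}

\begin{lemma}\label{lem:identities}
We have $\Delta_\gamma p=-3\xi$, and
\begin{align}
b^5\cM(h)&=2\sum s_js_k-\Delta_\gamma W-W\tr S,\label{eq:Maffine}\\
F(h)&=\mu\,{*dW}+\sum(s_j+s_k-W)\,e^{jk}a_i,\label{eq:Fframe}\\
dF(h)&=-\cM(h)\,u\vol_0.\label{eq:dF}
\end{align}
\end{lemma}

\begin{proof}
The definitions give $\Delta_\gamma z=b^4\dv(b^2U\nabla z)$. Hence
$$
\Delta_\gamma p=b^4\dv(b^{-3}\nabla u)=-3\xi,\qquad
b^5L_h(bz)=\Delta_\gamma z+z\tr S .
$$
Taking $z=W$ gives \eqref{eq:Maffine}. Since $L_h$ annihilates the components of
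$u$, taking $z=\mu$ gives $\Delta_\gamma\mu=-\mu\tr S$. Formula
\eqref{eq:Fframe} follows from $[\xi,\alpha_j,\alpha_k]=-a_i$. Finally,
$[\alpha_1,\alpha_2,\alpha_3]=\mu$, so
\begin{align*}
dF(h)&=(\mu\Delta_\gamma W-W\Delta_\gamma\mu)\vol_\gamma-[d\xi,d\xi,dp]\\
&=\Big(\Delta_\gamma W+W\tr S-2\sum s_js_k\Big)\mu\vol_\gamma,
\end{align*}
which is \eqref{eq:dF}.
\end{proof}

\section{Torus reduction and obstructions}\label{sec:reduction}

In this section we describe the invariant nearly parallel structures near a free
orbit, and then derive restrictions on compact examples. Let $\Lambda\subset\R^4$
be a lattice and let $T=\R^4/2\pi\Lambda$.

Let $h$ be as in section \ref{sec:convex}, and let $\theta$ be a connection form
on a principal $T$-bundle over the domain of $h$. Put
$\theta^0=\langle\xi,\theta\rangle$ and $\theta^i=\langle\alpha_i,\theta\rangle$.
The forms
\begin{gather*}
\theta^{123}=\tfrac16\det(\mu,\theta,\theta,\theta),\\
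\sigma=\sum e^i\wedge\theta^i=\langle dp\wedge\theta\rangle,\qquad
\tau=\sum e^{jk}\wedge\theta^i=\langle *dp\wedge\theta\rangle
\end{gather*}
do not depend on the coframe. For a positive function $V$ on the base, the
$3$-form
\begin{equation}\label{eq:ansatz}
\varphi=\theta^{123}+\theta^0\wedge\sigma-V\tau
\end{equation}
is positive and $T$-invariant, with adapted coframe
\begin{equation}\label{eq:coframe}
\eta^0=V^{-1/2}\theta^0,\qquad \eta^i=\theta^i,\qquad \epsilon^i=V^{1/2}e^i .
\end{equation}

\begin{proposition}\label{prop:local}
The form \eqref{eq:ansatz} satisfies $d\varphi=\psi$ if and only if $V=W$ and
$d\theta=F(h)$. In this case $W>0$ and $\cM(h)=0$. Conversely, near a free orbit,
every $T$-invariant $\Gtwo$-structure with $d\varphi=\psi$ is of the form
\eqref{eq:ansatz}.
\end{proposition}

\begin{proof}
By \eqref{eq:model} and \eqref{eq:coframe},
\begin{equation}\label{eq:psi}
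\psi=\sum\theta^0\wedge e^i\wedge\theta^{jk}-V\sum e^{jk}\wedge\theta^{jk}
-V\theta^0\wedge e^{123}.
\end{equation}
Write $d\theta=F^0\mu+\sum F^ia_i$. Using $\Delta_\gamma p=-3\xi$ for the last
identity, we find
\begin{align*}
d\theta^{123}&=\sum(\theta^0\wedge e^i+F^i)\wedge\theta^{jk},&
d\theta^0&=F^0+\sum s_i\,e^i\wedge\theta^i,\\
d\sigma&=-\sum e^i\wedge F^i,&
d\tau&=3\,\theta^0\wedge e^{123}.
\end{align*}
Since $dV\wedge\tau=*dV\wedge\sigma$, it follows that
\begin{align*}
d\varphi-\psi={}&\sum\big(F^i-(s_j+s_k-V)e^{jk}\big)\wedge\theta^{jk}
+(F^0-*dV)\wedge\sigma\\
&+\theta^0\wedge\Big(\sum e^i\wedge F^i-2Ve^{123}\Big).
\end{align*}
This vanishes if and only if $F^i=(s_j+s_k-V)e^{jk}$, $F^0=*dV$ and
$2\tr S-3V=2V$. Together with Lemma \ref{lem:identities}, this proves the first
two assertions.

Now let $\varphi$ be any invariant solution of $d\varphi=\psi$. Invariant forms
on a torus are closed, so $\psi$ vanishes on the orbits. By Lemma
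\ref{lem:plane}, near a free orbit there is an invariant adapted coframe in which
the $\epsilon^i$ are basic. Let $a_0,\dots,a_3\in\R^4$ generate the vertical
vectors dual to $\eta^0,\dots,\eta^3$. We can assume that
$V^{1/2}:=\det(a_0,\dots,a_3)$ is positive. Put $\mu=V^{-1/2}a_0$ and
$e^i=V^{-1/2}\epsilon^i$, let $(\xi,\alpha_i)$ be the basis dual to $(\mu,a_i)$,
and let $\theta$ be the connection whose horizontal spaces are orthogonal to the
orbits. Then \eqref{eq:ansatz} and \eqref{eq:psi} hold, with
$\sigma=\langle\beta\wedge\theta\rangle$ for $\beta=\sum e^i\alpha_i$.

The terms of degree three in $\theta$ in $d\varphi=\psi$ give $d\mu=\sum e^ia_i$.
In particular $\langle d\xi,\mu\rangle=-\langle\xi,d\mu\rangle=0$. So the only
term of $d\varphi-\psi$ which has degree two in $\theta$ and contains $\theta^0$
is $-\theta^0\wedge\langle d\beta\wedge\theta\rangle$, and therefore
$\langle d\beta,a_i\rangle=0$. Differentiating $\langle\beta,\mu\rangle=0$ gives
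$\langle d\beta,\mu\rangle=\sum e^i\wedge e^i=0$. Thus $\beta$ is closed, and
locally $\beta=dp$.

Put $b=1/|\mu|$ and $u=b\mu$. As
$e^{123}=\frac16\det(\mu,d\mu,d\mu,d\mu)=b^{-4}u^*\vol_0$, the map $u$ identifies
the orbit space locally with an open subset of $S^3$. Let
$h=\langle p,u\rangle$. From $\langle dp,u\rangle=0$ we get $p=hu+\nabla h$ and
$A_h=\langle dp,du\rangle=b\sum(e^i)^2>0$. Hence $\det A_h=b^3b^{-8}=b^{-5}$. So
$b$, $\mu$, $p$, $\sum(e^i)^2$ and $\xi$ are the objects associated with $h$ in
section \ref{sec:convex}.
\end{proof}

If $X_a$ denotes the vector field generated by $a\in\R^4$, then
\begin{equation}\label{eq:moment}
\varphi(X_a,X_{a'},X_{a''})=\det(\mu,a,a',a'').
\end{equation}
This formula defines $\mu$ as a smooth invariant function also where the action
is not free. Up to sign, it is a multi-moment map for $\psi$.

\begin{theorem}\label{thm:orbits}
Let $(M,\varphi)$ be a compact connected nearly parallel $\Gtwo$-manifold with an
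effective action of $T$ preserving $\varphi$. Then $u=\mu/|\mu|$ induces a
homeomorphism $M/T\to S^3$. The action is free except over finitely many points
$u_1,\dots,u_N$. Over $u_l$ the stabiliser is the circle generated by a primitive
vector $v_l\in\Lambda$ which is a positive multiple of $u_l$. Moreover,
$$
v_1+\dots+v_N=0,\qquad \pi_1(M)\cong\Lambda/(\Z v_1+\dots+\Z v_N),
$$
and the $v_l$ span $\R^4$.
\end{theorem}

\begin{proof}
A non-trivial stabiliser $K$ embeds in $\Gtwo$, so $\dim K\le2$, and it fixes the
tangent space of the orbit. The subspace fixed by $K$ is closed under the cross
product, so it has dimension at most three, and at most one if $\dim K=2$. Hence
$\dim K=1$ and the orbit is associative. Then $K$ is an abelian subgroup of the
group $\SU(2)$ which fixes an associative plane pointwise. So it is a circle,
acting on the normal space $\C^2$ with weights $(1,-1)$. Such orbits are
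isolated. By \eqref{eq:moment}, on each of them $\mu$ is a positive multiple of
one of the two primitive generators of $K$, which we call $v$.

By Proposition \ref{prop:local}, $u$ is a local diffeomorphism on the space of
free orbits. At a special orbit, let $a_1,a_2,a_3$ generate an oriented
orthonormal basis of the tangent space of the orbit. We have
$$
d\det(\mu,v,a_j,a_k)=\pm\psi(X_v,X_{a_j},X_{a_k},\cdot).
$$
By \eqref{eq:model}, the quadratic Taylor polynomials on $\C^2$ of these three
determinants are therefore, up to sign, the components $x_i$ of the
hyperk\"ahler moment map of $K$. This is the Hopf map, which identifies $\C^2/K$
with $\R^3$. Smooth $K$-invariant functions are smooth functions of $x$ and $|x|$
\cite{Schwarz}. So, in a suitable chart of $S^3$, $u$ is a $C^1$ map of the form
$x\mapsto x+O(|x|^2)$. Thus $M/T\to S^3$ is a local homeomorphism, hence a
covering, and hence a homeomorphism.

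The free orbits form a principal bundle $P$ over
$S^3\setminus\{u_1,\dots,u_N\}$. Its Chern class on a small sphere around $u_l$
is $\pm v_l$. The sign does not depend on $l$. Indeed, it is determined by the
linear model above, in which $\det(v,a_1,a_2,a_3)>0$, and all primitive
generators of circles in $\SU(2)$ are conjugate. The sum of the small spheres
is a boundary, so $\sum_lv_l=0$. As $M\setminus P$ has codimension four,
$\pi_1(M)=\pi_1(P)$, and the homotopy sequence of $P$ gives the stated group. It
is finite by Myers' theorem, so the $v_l$ span $\R^4$.
\end{proof}

\begin{corollary}\label{cor:betti}
In the situation of Theorem \ref{thm:orbits} we have
$$
b_2(M)=N-5,\qquad b_3(M)=3N-10 .
$$
If $M$ is simply connected, then it is proper and its integral homology has no
torsion.
\end{corollary}

\begin{proof}
Let $\mathbb F$ be a field such that the $v_l$ span
$E=\Lambda\otimes\mathbb F$, and consider the Leray spectral sequence of
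$u\colon M\to S^3$. For $1\le q\le4$, the sheaf $R^qu_*\mathbb F$ is the subsheaf
of the constant sheaf $\bigwedge^qE^*$ obtained by replacing the stalk at each
$u_l$ by $\ker\iota_{v_l}$, which has codimension $\binom3{q-1}$. These kernels
have zero intersection. Hence
$$
E_2^{0,q}=E_2^{2,q}=0,\qquad \dim E_2^{1,q}=N\tbinom3{q-1}-\tbinom4q ,
$$
and $\dim E_2^{3,q}=\binom4q$, the last formula being valid also for $q=0$.

The space $E_\infty^{3,q}$ is spanned by the Poincar\'e duals of the
$(4-q)$-cycles of a free orbit. For $q\le3$ these cycles are null-homologous in
$M$, because $E_2^{0,4-q}=0$. So $d_2\colon E_2^{1,q}\to E_2^{3,q-1}$ is onto,
and
$$
\dim H^{q+1}(M;\mathbb F)=N\tbinom3{q-1}-\tbinom5q,\qquad 1\le q\le4 .
$$
Taking $\mathbb F=\mathbb Q$ gives the Betti numbers. If $M$ is simply connected,
every field is allowed, so there is no torsion.

Since $b_3=3b_2+5>0$, $M$ is not $3$-Sasakian. Suppose that the cone has holonomy
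$\SU(4)$. Its K\"ahler form $\omega$ is unique up to sign, so it is
$T$-invariant. The $\Spin(7)$-form is the sum of a multiple of $\omega^2$ and the
real part of a non-zero parallel $(4,0)$-form $\Omega$, so $\Omega$ is invariant
too. Contraction with $r\partial_r$ provides invariant primitives of $\omega$ and
$\Omega$, so both forms vanish on the free orbits. This is impossible, since
$\Omega$ is non-zero on every Lagrangian plane.
\end{proof}

\section{Solutions with point sources}\label{sec:sources}

In this section we solve $\cM(h)=m$ for measures $m$ close to a uniform one, and
we determine the behaviour of the solution at a point mass. We identify functions
with distributions by means of $\vol_0$. For $h=1$ we have $b=1$, $W=w=\frac65$
and $\cM(1)=\frac{12}5$.

Denote by $L^r_n$ the Sobolev space of functions with $n$ derivatives in $L^r$.
Let $\mathcal X\subset L^{4/3}_5(S^3)$ and
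$\mathcal Y\subset L^{4/3}_{-1}(S^3)=(L^4_1(S^3))^*$ be the subspaces of elements
which annihilate the four components of $u$. The embedding $L^4_1\subset C^0$ is
compact. Hence finite measures belong to $L^{4/3}_{-1}$, and a weakly convergent
sequence of measures converges in the norm of this space.

\begin{proposition}\label{prop:ift}
The operator $\cM$ extends to a diffeomorphism from a neighbourhood of $1$ in
$\mathcal X$ onto a neighbourhood of $\frac{12}5$ in $\mathcal Y$. On the first
neighbourhood, $\gamma\in C^0$, $W\in L^2$ and $F(h)\in L^1$ depend continuously
on $h$, and \eqref{eq:dF} holds in the sense of distributions.
\end{proposition}

\begin{proof}
In dimension three, $L^{4/3}_3$ is a Banach algebra, it is contained in
$L^{12}_1\subset C^0$, and it acts by multiplication on
$L^{4/3}_1\subset L^{12/5}$. So, for $h$ near $1$, the tensors $A_h$, $U$ and $b$
depend smoothly on $h$ as elements of $L^{4/3}_3$, and $A_b$, $w$ and $W$ do so
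as elements of $L^{4/3}_1$. The first term of \eqref{eq:M} then lies in $L^1$,
and $L_hw=\dv(U\nabla w)+w\tr U$ lies in $L^{4/3}_{-1}$. Thus $\cM$ is a smooth
map into $L^{4/3}_{-1}$. In \eqref{eq:F} we have $dW\in L^{4/3}$,
$\xi,d\mu\in L^{12}$ and $W,d\xi\in L^{12/5}$, and the other factors are
continuous. So $h\mapsto F(h)\in L^1$ is continuous, and \eqref{eq:dF} follows by
density. Pairing \eqref{eq:dF} with a constant shows that $\cM(h)\in\mathcal Y$.

Let $D=-\Delta-3$, where $\Delta=\dv\nabla$ is the round Laplacian, so that
$\tr A_z=-Dz$. Differentiating at $h=1$ in the direction $z$ gives
\begin{gather*}
\dot b=\tfrac15Dz,\qquad (L_hb)^{\displaystyle\cdot}=-2Dz-\tfrac15D^2z,\qquad
\dot w=\tfrac2{25}(8D-D^2)z,\\
\big(2\tr((\cof A_b)A_h)\big)^{\displaystyle\cdot}=-2Dz-\tfrac45D^2z,\qquad
(L_hw)^{\displaystyle\cdot}=-\tfrac{12}5Dz-D\dot w .
\end{gather*}
Therefore the derivative of $\cM$ at $1$ is the self-adjoint elliptic operator
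$$
-\tfrac2{25}\,D\,(D^2+2D-5).
$$
On spherical harmonics of degree $n$, the operator $D$ is multiplication by the
integer $(n-1)(n+3)$, and $t^2+2t-5$ has no integer root. So the kernel consists
of the linear functions, and the derivative is an isomorphism
$\mathcal X\to\mathcal Y$. The inverse function theorem completes the proof.
\end{proof}

For the rest of this section, let $h$ belong to the neighbourhood of Proposition
\ref{prop:ift} and suppose that
\begin{equation}\label{eq:sources}
\cM(h)=\sum_{l=1}^Nm_l\,\delta_{u_l},\qquad m_l>0,
\end{equation}
with distinct points $u_l$. To work near a point of $S^3$, we extend $h$, $b$ and
$w$ homogeneously with degree one, and restrict them to the affine tangent
hyperplane $\{(1,x):x\in\R^3\}$ at that point. We keep the same letters for the
restrictions, and write $\partial$ for derivatives in $x$. In this chart
\begin{equation}\label{eq:chart}
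\begin{gathered}
\mu=(1,x)/b,\qquad p=(h-x\cdot\partial h,\partial h),\qquad
\xi=(b-x\cdot\partial b,\partial b),\\
\gamma=b^{-1}\partial^2h,\qquad W=w/b .
\end{gathered}
\end{equation}
The identity $\det A_z=(1+|x|^2)^{5/2}\det\partial^2z$ and its polarisation turn
the definitions of $b$ and $w$, and equation \eqref{eq:sources}, into
\begin{equation}\label{eq:system}
\begin{gathered}
\det\partial^2h=b^{-5},\qquad \tr(U\partial^2b)=\tfrac52\,b^{-6}w,\\
\dv(U\partial w)=2\tr\big((\cof\partial^2b)\,\partial^2h\big)-m\,\delta_0
\end{gathered}
\end{equation}
near $x=0$. Here $U=\cof\partial^2h$, and $m\ge0$ is the mass at the chosen
point.

We write $f=O_*(|x|^a)$ if $f$ is smooth on a punctured ball and
$|\partial^nf|\le C_{n,\delta}|x|^{a-n-\delta}$ for all $n\ge0$ and all
$\delta>0$. For tensors, this refers to the coefficients.

\begin{lemma}\label{lem:expansion}
The function $h$ is smooth away from the points $u_l$. In the chart centred at
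$u_l$,
$$
\partial^2h=\partial^2h(0)+O_*(|x|),\qquad b=b(0)+O_*(|x|),\qquad w=w_0+O_*(1),
$$
where $w_0$ is the positive solution of
$\dv(U(0)\partial w_0)=-m_l\delta_0$ which is homogeneous of degree $-1$.
\end{lemma}

\begin{proof}
We use interior $L^r$ regularity for linear elliptic equations with continuous
coefficients, in divergence and non-divergence form, and the Schauder estimates
\cite{GT,Morrey}. All the spaces below are local.

The right hand side of the last equation in \eqref{eq:system} is a finite
measure. So $w\in L^r_1$ for all $r<\frac32$, and $w\in L^r$ for all $r<3$. The
second equation gives $b\in L^r_2$ for all $r<3$, so $\partial b\in L^t$ for all
$t<\infty$. Differentiating the first equation, we get $h\in L^t_3$ for all
$t<\infty$. Thus $b$ and $\partial^2h$ are of class $C^{0,\alpha}$ for every
$\alpha<1$. The function $w_1=w-w_0$ satisfies
$$
\dv(U\partial w_1)=2\tr\big((\cof\partial^2b)\,\partial^2h\big)
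-\dv\big((U-U(0))\partial w_0\big).
$$
The first term on the right is in $L^r$ for all $r<\frac32$, and the vector field
in the second term is in $L^r$ for all $r<3$. Hence $w_1\in L^r_1$ for all $r<3$,
and $w_1\in L^t$ for all $t<\infty$.

Let $q$ be the Taylor polynomial of degree two of $h$ at $0$, and put
$$
H_\varepsilon(x)=\frac{(h-q)(\varepsilon x)}{\varepsilon^3},\quad
B_\varepsilon(x)=\frac{b(\varepsilon x)-b(0)}{\varepsilon},\quad
Z_\varepsilon(x)=w_1(\varepsilon x).
$$
Call a family \emph{controlled} in a function space if, on each compact subset of
$\R^3\setminus\{0\}$, its norm is $O(\varepsilon^{-\delta})$ for every
$\delta>0$. We have shown that $H_\varepsilon$, $B_\varepsilon$ and
$Z_\varepsilon$ are controlled in $C^{2,1/2}$, in $C^{0,1/2}$ and in every $L^t$,
respectively. Set $A_\varepsilon=\partial^2q+\varepsilon\partial^2H_\varepsilon$,
$U_\varepsilon=\cof A_\varepsilon$ and
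$b_\varepsilon=b(0)+\varepsilon B_\varepsilon$. Away from the origin,
\begin{align}
\tr(U_\varepsilon\partial^2B_\varepsilon)
&=\tfrac52\,b_\varepsilon^{-6}(w_0+\varepsilon Z_\varepsilon),\label{eq:B}\\
\dv(U_\varepsilon\partial Z_\varepsilon)
&=2\tr\big((\cof\partial^2B_\varepsilon)A_\varepsilon\big)
-\dv\Big(\frac{U_\varepsilon-U(0)}{\varepsilon}\,\partial w_0\Big),\label{eq:Z}\\
\tr(U_\varepsilon\partial^2\partial_iH_\varepsilon)
&=-5\,b_\varepsilon^{-6}\,\partial_iB_\varepsilon.\label{eq:H}
\end{align}
In any H\"older space in which $\partial^2H_\varepsilon$ is controlled, so is
$(U_\varepsilon-U(0))/\varepsilon$, and $U_\varepsilon\to U(0)$. Hence the
constants in the linear estimates do not depend on $\varepsilon$.

By \eqref{eq:B}, $B_\varepsilon$ is controlled in every $L^t_2$. Applying
\eqref{eq:Z}, \eqref{eq:B} and \eqref{eq:H} in this order, we find that
$Z_\varepsilon$, $B_\varepsilon$ and $H_\varepsilon$ are controlled in
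$C^{1,1/2}$, $C^{2,1/2}$ and $C^{3,1/2}$. Each repetition of these three steps
gains one derivative. So the three families are controlled in every $C^n$, which
gives the expansions. At a point with $m=0$ we have $w_0=0$, and the same steps
on a ball, without rescaling, show that $h$ is smooth.
\end{proof}

Since $W$ is close to $\frac65$ only in an integral norm, its positivity needs a
separate argument.

\begin{lemma}\label{lem:positive}
There is a neighbourhood of $1$ in $\mathcal X$, independent of $N$, $u_l$ and
$m_l$, in which every solution of \eqref{eq:sources} has $W>0$ away from the
points $u_l$.
\end{lemma}

\begin{proof}
We have $\tr S=\frac52W$ and $\sum s_js_k\le\frac13(\tr S)^2$. So, away from the
$u_l$, formula \eqref{eq:Maffine} gives
\begin{equation}\label{eq:super}
\Delta_\gamma W\le\tfrac53W^2 .
\end{equation}
By Lemma \ref{lem:expansion}, $W$ tends to $+\infty$ at each $u_l$. Thus
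$f=\max(-W,0)$ is a Lipschitz function which vanishes near these points.
Multiplying \eqref{eq:super} by $f$ and integrating with respect to $\gamma$, we
obtain
$$
\|df\|_{L^2}^2\le\tfrac53\int f^3\vol_\gamma
\le\tfrac53\,\|f\|_{L^2}\|f\|_{L^4}^2 .
$$
For $h$ near $1$, the metric $\gamma$ is uniformly equivalent to the round one,
and $\|W-\frac65\|_{L^2}$ is small. So $\|f\|_{L^2}$ is small, and $f$ vanishes
on at least half of $S^3$. The Sobolev--Poincar\'e inequality then gives
$\|f\|_{L^4}\le C\|df\|_{L^2}$ with a uniform constant $C$. If the neighbourhood
is small enough, the two inequalities force $f=0$. Hence $W\ge0$, and the strong
maximum principle applied to \eqref{eq:super} gives $W>0$.
\end{proof}

\section{Compact examples}\label{sec:compact}

In this section we construct compact manifolds from the solutions of section
\ref{sec:sources}. By Theorem \ref{thm:orbits}, every simply connected example
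determines data of the following kind.

\begin{definition}
A \emph{balanced configuration} is a set of distinct vectors
$v_1,\dots,v_N\in\R^4$ with sum zero, which generate a lattice $\Lambda$ of rank
four and are primitive in $\Lambda$. Its \emph{measure} is
$$
m_v=2\pi\sum_{l=1}^N|v_l|\,\delta_{u_l},\qquad u_l=v_l/|v_l| .
$$
\end{definition}

We will need a removable singularity lemma, whose proof is the argument of
DeTurck and Kazdan \cite{DK}.

\begin{lemma}\label{lem:removable}
Let $Z$ be a compact submanifold of codimension four in a $7$-manifold $M$. Let
$\varphi$ be a positive $3$-form on $M$, locally of class $L^r_1$ for all
$r<\infty$, which is smooth and satisfies $d\varphi=\psi$ on $M\setminus Z$. Then
$\varphi$ is smooth for a smooth structure on $M$ which is $C^1$-compatible with
the given one and agrees with it on $M\setminus Z$.
\end{lemma}

\begin{proof}
The metric $g=g_\varphi$ is of class $L^r_1$, so it has harmonic coordinates of
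class $L^r_2$ for all $r<\infty$, and these are smooth away from $Z$. In such
coordinates $g$ is still of class $L^r_1$, and away from $Z$ the Einstein
equation takes the form
$$
\partial_c(g^{cd}\partial_dg_{ab})=Q_{ab}(g,\partial g)-\tfrac34g_{ab},
$$
with $Q$ quadratic in $\partial g$. The usual cut-off functions around $Z$ have
gradients tending to zero in $L^2$. So this equation holds weakly across $Z$, as
do $d\varphi=\psi$ and $d\psi=0$. Its right hand side is in every $L^r$, and
elliptic regularity shows that $g$ is $C^{1,\alpha}$, and then smooth. Harmonic
functions are therefore smooth in these charts, which thus form a smooth atlas.
Finally, $\varphi$ is smooth because $d+d^*$ is elliptic.
\end{proof}

\begin{theorem}\label{thm:existence}
In the space of finite positive measures on $S^3$ with the weak topology, there
is an open neighbourhood $\mathcal U$ of $\frac{12}5\vol_0$ with the following
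property. Every balanced configuration with $m_v\in\mathcal U$ arises, as in
Theorem \ref{thm:orbits}, from a compact simply connected nearly parallel
$\Gtwo$-manifold $(M,\varphi)$ with an effective action of $T=\R^4/2\pi\Lambda$
preserving $\varphi$. Moreover,
$$
\mathrm{Vol}(M,g_\varphi)\le C\,\mathrm{Vol}(\R^4/\Lambda),
$$
where $C$ does not depend on the configuration.
\end{theorem}

\begin{proof}
The condition $\sum_lv_l=0$ says that $m_v\in\mathcal Y$. So, if $\mathcal U$ is
small, Proposition \ref{prop:ift} gives a solution of $\cM(h)=m_v$ to which
Lemmas \ref{lem:expansion} and \ref{lem:positive} apply. On
$B=S^3\setminus\{u_1,\dots,u_N\}$ the function $h$ is smooth and $W>0$. By
\eqref{eq:dF}, the form $F=F(h)$ is closed on $B$, and its integral over a small
sphere around $u_l$ is $-2\pi v_l$. These spheres generate $H_2(B;\Z)$. Hence $F$
is the curvature of a connection $\theta$ on a principal $T$-bundle $P\to B$. By
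Proposition \ref{prop:local},
$$
\varphi=\theta^{123}+\theta^0\wedge\sigma-W\tau
$$
is nearly parallel on $P$. It remains to extend it over the points $u_l$.

Fix $v=v_l$, work in the chart \eqref{eq:chart} centred at $u_l$, and put
$c=|v|\,b(0)$. After an orientation preserving linear change of $x$ we can assume
that $\gamma(0)$ is the Euclidean metric, with Hodge operator $*_0$. Then $U(0)$
becomes a multiple of the identity, and Lemma \ref{lem:expansion} gives
\begin{equation}\label{eq:orders}
\begin{gathered}
\mu=v/c+O_*(|x|),\qquad \xi=O_*(1),\qquad \langle\xi,v\rangle=c+O_*(|x|),\\
\gamma=\gamma(0)+O_*(|x|),\qquad dp=\sum\alpha_i(0)\,dx^i+O_*(|x|),\\
\langle\alpha_i(0),v\rangle=0,\qquad W=W_0+O_*(1),
\end{gathered}
\end{equation}
where $W_0$ is a constant multiple of $1/|x|$. By \eqref{eq:F},
$$
F=c^{-1}v\,{*_0dW_0}+F_1,\qquad F_1=O_*(|x|^{-1}).
$$
Integrating over shrinking spheres shows that $W_0=c/(2|x|)$. The form $F_1$ is
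closed, and radial integration gives a primitive
$$
\zeta_x=\int_0^1t\,\iota_x(F_1)_{tx}\,dt,\qquad d\zeta=F_1,\qquad \zeta=O_*(1).
$$

Consider the Hopf bundle $\C^2\setminus\{0\}\to\R^3\setminus\{0\}$, given by a
quadratic map $z\mapsto x$, with its standard connection form $\vartheta$, where
$d\vartheta=*_0d(1/(2|x|))$. Since $v$ is primitive, $T$ is the product of the
circle generated by $v$ and a subtorus $T'$. Let $dy$ be the Maurer--Cartan form
of $T'$. A punctured $3$-ball is simply connected, so a $T$-bundle with
connection over it is determined by its curvature. Hence, over such a ball around
$u_l$, we can identify $P$ with the product of a punctured ball in $\C^2$ and
$T'$, in such a way that
$$
\theta=v\,\vartheta+dy+\zeta .
$$
Adding $\{0\}\times T'$ for every $l$, we obtain a compact $T$-manifold $M$.

Put $dy^i=\langle\alpha_i(0),dy\rangle$. These forms are a coframe of $T'$.
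Consider
$$
\varphi_0=dy^{123}+\sum\big(c\,\vartheta\wedge dx^i-W_0\,dx^{jk}\big)\wedge dy^i .
$$
Up to sign, the three $2$-forms in brackets are the hyperk\"ahler forms of the
Gibbons--Hawking metric $W_0^{-1}c^2\vartheta^2+W_0|dx|^2$, which is a Euclidean
metric on $\C^2$ \cite{GH}. So $\varphi_0$ is a positive form with constant
coefficients on $\C^2\times T'$.

We now compare $\varphi$ with $\varphi_0$ in the coordinates $(z,y)$. An $n$-form
on the base which is $O_*(|x|^a)$ pulls back to a form which is
$O_*(|z|^{2a+n})$. In particular $\zeta=O_*(|z|)$ and $W_0=O_*(|z|^{-2})$. Also
$\vartheta=O_*(|z|^{-1})$. By \eqref{eq:orders}, the form $\vartheta$ enters
$\theta^{123}$, $\sigma$ and $\tau$ only with coefficients which are $O_*(|x|)$.
Therefore
\begin{align*}
\theta^{123}&=dy^{123}+O_*(|z|),&
\theta^0&=c\,\vartheta+O_*(1),\\
\sigma&=\sum dx^i\wedge dy^i+O_*(|z|^2),&
\tau&=\sum dx^{jk}\wedge dy^i+O_*(|z|^3).
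\end{align*}
Together with $W=W_0+O_*(1)$, this gives
$$
\varphi=\varphi_0+O_*(|z|).
$$
So $\varphi$ extends to a continuous positive form on $M$, whose first
derivatives are $O(|z|^{-\delta})$ for every $\delta>0$. By Lemma
\ref{lem:removable} it is a smooth nearly parallel structure. The torus acts
continuously by isometries, and hence smoothly. By construction the vectors of
Theorem \ref{thm:orbits} are the $v_l$, so $M$ is simply connected. Finally,
\eqref{eq:coframe} gives
$$
\mathrm{Vol}(M,g_\varphi)=(2\pi)^4\,\mathrm{Vol}(\R^4/\Lambda)\int_{S^3}W\vol_\gamma,
$$
and the integral is uniformly bounded by Proposition \ref{prop:ift}.
\end{proof}

\begin{theorem}\label{thm:main}
There is an integer $n_0$ such that, for every $n\ge n_0$, there are infinitely
many pairwise non-homothetic compact simply connected nearly parallel
$\Gtwo$-manifolds $(M,\varphi)$ with an effective action of a four-torus
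preserving $\varphi$, and with
$$
b_2(M)=n,\qquad b_3(M)=3n+5 .
$$
All of them are proper, that is, their cones have holonomy $\Spin(7)$.
\end{theorem}

\begin{proof}
Put $N=n+5$. The Einstein constant is fixed by our normalisation. So, by Theorem
\ref{thm:existence} and Corollary \ref{cor:betti}, it suffices to find balanced
configurations of $N$ vectors with $m_v\in\mathcal U$ and with
$\mathrm{Vol}(\R^4/\Lambda)$ arbitrarily small.

Take the first $N$ terms of an equidistributed sequence in $S^3$, subtract their
mean, and multiply by $\frac{12}5\mathrm{Vol}(S^3)/(2\pi N)$. This gives vectors
$x_1,\dots,x_N$ with sum zero, and the measures
$m_x=2\pi\sum_l|x_l|\delta_{x_l/|x_l|}$ converge weakly to $\frac{12}5\vol_0$ as
$N\to\infty$. Fix $N$ so large that $m_x\in\mathcal U$. After a small
perturbation preserving the sum, we can assume that the $x_l$ have distinct
directions and non-zero coordinates, that $x_1,\dots,x_4$ is a basis, and that
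$x_5$ is not a rational combination of this basis.

Given non-zero real numbers $s$ and $t$, there are pairs of coprime integers
$(s_\nu,t_\nu)$ with $(s_\nu,t_\nu)/\nu\to(s,t)$ as $\nu\to\infty$. Indeed, by
the prime number theorem we can take $|s_\nu|$ to be prime, and then take
$t_\nu=\nu t+O(1)$ not divisible by it. We use this to choose vectors
$y_1,\dots,y_N\in\Z^4$, depending on $\nu$, with $y_l/\nu\to x_l$. We take the
first two coordinates of each of $y_1,\dots,y_{N-1}$ to be coprime, and also the
last two coordinates of $y_N$. In each of the four coordinates at least one entry
is still free, so we can arrange that $\sum_ly_l=0$.

The vectors $v_l=y_l/\nu$ are primitive in $\nu^{-1}\Z^4$, and hence in the
lattice $\Lambda_\nu$ which they generate. For large $\nu$ they form a balanced
configuration with $m_v\in\mathcal U$. The index of $\Z v_1+\dots+\Z v_4$ in
$\Lambda_\nu$ tends to infinity. Otherwise, along a subsequence, the coordinates
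of $v_5$ in the basis $v_1,\dots,v_4$ would have bounded denominators, and $x_5$
would be a rational combination of $x_1,\dots,x_4$. Since $\det(v_1,\dots,v_4)$
stays bounded, $\mathrm{Vol}(\R^4/\Lambda_\nu)\to0$.
\end{proof}

\begin{example}
The primitive vectors of $\Z^4$ of length at most $R\ge1$ form a balanced
configuration. By M\"obius inversion, primitive vectors have asymptotic density
$90/\pi^4$ in every cone with piecewise smooth cross-section. So, after a
suitable rescaling of the vectors, the measures of these configurations converge
weakly to $\frac{12}5\vol_0$. For all large $R$, Theorem \ref{thm:existence} gives
a proper nearly parallel $\Gtwo$-manifold with $b_2\sim45R^4/\pi^2$.
\end{example}

\begin{remark}
The proof gives no explicit value of $n_0$. We do not know whether every balanced
configuration is realised. The smallest case allowed by Corollary
\ref{cor:betti} is $N=5$, which would be a $2$-connected manifold with $b_3=5$.
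\end{remark}

\end{document}
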